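\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bsA}{{\boldsymbol{A}}}
\newcommand{\bsF}{{\boldsymbol{F}}}
\newcommand{\bsI}{{\boldsymbol{I}}}
\newcommand{\bsK}{{\boldsymbol{K}}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
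\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reduction of the Davey--Stewartson I Equation]{A Jost--Pais-Type Reduction of the
Davey--Stewartson I Equation and a Sharp Threshold for Blow-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q55, 35B44; Secondary: 37K15, 47B10, 47G10.}
\keywords{Davey--Stewartson I equation, operator-valued Jost solutions, Fredholm
determinants, Lieb--Thirring inequalities, blow-up, scattering.}

\begin{abstract}
We determine the threshold for blow-up in the Hamiltonian Davey--Stewartson I equation
\begin{equation*}
i q_t+\Delta q+2\big[\partial_x\partial_y^{-1}|q|^2+\partial_y\partial_x^{-1}|q|^2\big]q=0 .
\end{equation*}
An operator-valued Jost solution assigns to $q$ a Hilbert--Schmidt operator $\bsF$ with
$\det(\bsI+\bsF^*\bsF)=\exp(\|q\|_{L^2}^2)$. We prove that an $H^1$ solution is global if
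$\ln(1+\|\bsF\|^2)<\sqrt3\,\pi$, and that it scatters if, in addition, its variance is finite.
The condition holds for all data of mass less than $\sqrt3\,\pi$, and also for some data of
arbitrarily large mass. The constant is optimal: there is an explicit positive standing wave
$Q$ of mass $\sqrt3\,\pi$, and the solution with datum $\lambda Q$ scatters for $0<\lambda<1$ and
blows up for $\lambda>1$. This proves the existence and instability of standing waves, and the
dispersion below their mass, conjectured by Frauendiener, Klein, Muhammad, and Stoilov. The
proof rests on a reduction to two one-dimensional equations and on a sharp nonlinear
Lieb--Thirring inequality.

With one-sided antiderivatives there is no threshold: we show that every datum in
$L^2(\bbR^2)$ obeys a global $L^4$ bound and scatters.
\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
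\section{Introduction} \label{s1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The subject of this paper is the behavior of large solutions of the Davey--Stewartson~I
equation, which in characteristic coordinates reads
\begin{equation} \label{DS}
i q_t+\Delta q+2\e\big[\partial_x\partial_y^{-1}|q|^2+\partial_y\partial_x^{-1}|q|^2\big]q=0,
\quad (x,y)\in\bbR^2, \; \e=\pm1 .
\end{equation}
The equation is critical for the mass $m(q)=\|q\|_{L^2}^2$, and its nonlinearity loses a
derivative. It is determined only after the antiderivatives are specified. The two customary
choices are
\begin{align}
\partial_y^{-1}&=\frac12\bigg(\int_{-\infty}^y-\int_y^{\infty}\bigg), &
\partial_x^{-1}&=\frac12\bigg(\int_{-\infty}^x-\int_x^{\infty}\bigg), \label{ham} \\
\partial_y^{-1}&=\int_{-\infty}^y, & \partial_x^{-1}&=\int_{-\infty}^x . \label{rad}
\end{align}
We call the resulting equations the \emph{Hamiltonian problem} and the \emph{radiation
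problem}. In the first one the reflection $x\mapsto -x$ reverses $\e$, so there we take $\e=1$.

For systems of this elliptic--hyperbolic type, Ghidaglia and Saut \cite{GS90} constructed global
weak solutions of small mass. Local solutions for regular data were obtained in \cite{LP93},
\cite{Ha97}, and global solutions for small, regular, decaying data in \cite{HH96},
\cite{Ch99}. The radiation problem is linearized by inverse scattering \cite{NP82},
\cite{Ni88}, \cite{FS90}, which yields global solutions for Schwartz data \cite{FS92}. In the
Hamiltonian problem the scattering data evolve nonlinearly. Frauendiener, Klein, Muhammad, and
Stoilov \cite{FKMS22} studied it numerically. They conjectured that it has a positive,
exponentially localized standing wave, that this wave is unstable toward both dispersion and
finite-time blow-up, and that its mass separates the two behaviors for localized data. We know
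of no earlier proof of a sharp criterion for global existence. See \cite{KS21} for a survey.

Our starting point is the reduction theory of Carey, Gesztesy, Potapov, Sukochev, and Tomilov
\cite{CGPST14}, an infinite-dimensional extension of \cite{JP51}, \cite{GM03}. These authors
treat an integral operator with an operator-valued semi-separable kernel through a linear
differential equation in the fiber Hilbert space, and they express its Fredholm determinant as a
determinant in that fiber. We take $\cH=L^2(\bbR;dy)$ as the fiber. The Lax system of \eqref{DS}
then has a $\cB(\cH)$-valued Jost solution $W(\cdot)$. For $\e=1$, the operator $\bsF$ with
integral kernel $F(x,\cdot)=W(x)q(x,\cdot)$ satisfies
\begin{equation} \label{1.4}
{\det}_{L^2(\bbR)}(\bsI+\bsF^*\bsF)={\det}_{\cH}\big(W(\infty)W(\infty)^*\big)=e^{m(q)} .
\end{equation}
Thus the mass is the sum of the numbers $\ln(1+\sigma^2)$ over the singular values $\sigma$ of
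$\bsF$. It turns out that blow-up is governed by the largest term alone,
\begin{equation} \label{ell}
\ell(q)=\ln\big(1+\|\bsF\|^2\big)\leq m(q).
\end{equation}
Our principal result, Theorem \ref{t4.5}, states that for the Hamiltonian problem with datum
$q_0\in H^1(\bbR^2)$,
\begin{equation} \label{1.6}
\ell(q_0)<\sqrt3\,\pi \quad \text{implies that the solution is global and bounded in $H^1$.}
\end{equation}
If the variance of $q_0$ is finite, this solution also scatters.

The constant in \eqref{1.6} cannot be improved. For $\phi_1,\phi_2\in L^2(\bbR)$ of equal mass
$m>0$, put $\mu_j(x)=\int_{-\infty}^x dx'\,|\phi_j(x')|^2$ and
\begin{equation} \label{rank1}
q[\phi_1,\phi_2](x,y)=\frac{(e^m-1)^{1/2}\,e^{(\mu_1(x)+\mu_2(y))/2}\,\phi_1(x)\phi_2(y)}
{e^m-1+(e^{\mu_1(x)}-1)(e^{\mu_2(y)}-1)} .
\end{equation}
We show that \eqref{rank1} solves the Hamiltonian problem whenever $\phi_1$ and $\phi_2$ solve
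the focusing quintic Schr\"odinger equation
\begin{equation} \label{NLS}
i\phi_t+\phi_{xx}+\tfrac14|\phi|^4\phi=0 .
\end{equation}
In particular, $e^{2it}Q$ is a standing wave of mass $\sqrt3\,\pi$, where
\begin{equation} \label{Q}
Q=q[\phi_*,\phi_*], \quad \phi_*(x)=12^{1/4}\cosh(2x)^{-1/2}.
\end{equation}
The datum $\lambda Q$ scatters for $0<\lambda<1$ and blows up for $\lambda>1$
(Theorem \ref{t4.6}). This establishes the conjectured standing wave, its instability, and
dispersion below its mass. On the other hand, a larger mass does not force blow-up, even for
positive Gaussians (Remark \ref{r4.7}).

Section \ref{s2} constructs the Jost solution and uses it to conjugate \eqref{DS} to a
Schr\"odinger equation with separated potentials. Section \ref{s3} proves the nonlinear
Lieb--Thirring inequality behind \eqref{1.6}, and Section \ref{s4} treats the Hamiltonian
problem. In Section \ref{s5} we show that all solutions of the radiation problem scatter in the
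critical space $L^2(\bbR^2)$, for both signs of $\e$. Appendix \ref{sA} collects the facts on
linear Schr\"odinger equations that we need.

We close with our notation. The scalar product $(\cdot,\cdot)_{\cH}$ is linear in its second
entry, and $fg^*$ is the operator $h\mapsto(g,h)_{\cH}f$. The bounded and the Hilbert--Schmidt
operators are denoted by $\cB(\cH)$ and $\cB_2(\cH)$, and an unmarked norm is an operator norm.
We identify $L^2(\bbR^2)$ with $L^2(\bbR;\cH)$ by writing $q(x)=q(x,\cdot)$, with norm
$\|\cdot\|_2$ and mass $m(q)=\|q\|_2^2$. A prime on a function denotes its derivative in the
outer variable. We write $X=(x,y)$ and $q^\top(x,y)=q(y,x)$. On $\bbR$ or $\bbR^2$, $\Sigma$ is
the space of $H^1$ functions whose products with the coordinates lie in $L^2$. Differentials
are taken over the reals. Finally, $J$ is an interval containing $0$, and equations hold in the
sense of distributions.

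%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Operator-Valued Jost Solutions and Reduction to the Fiber} \label{s2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we construct two nonlinear transformations of $L^2(\bbR;\cH)$ and compute their
effect on the Schr\"odinger equation; the outcome is Theorem \ref{t2.6}. The first transformation
is adapted to \eqref{DS}. The second will remove the loss of derivatives. They can be treated
together under the following assumption.

\begin{hypothesis} \label{h2.1}
Let $\cH=L^2(\bbR)$ and $\e=\pm1$. Let $\Gamma$ be one of the two maps defined for
$f,g\in\cH$ by
\begin{equation} \label{2.1}
(\Gamma_0(f,g)h)(y)=f(y)\int_{-\infty}^y dy'\,\ol{g(y')}h(y'), \qquad
\Gamma_1(f,g)=\tfrac12 fg^* .
\end{equation}
\end{hypothesis}

In both cases,
\begin{equation} \label{2.2}
\|\Gamma(f,g)\|_{\cB_2(\cH)}\leq\|f\|_{\cH}\|g\|_{\cH}, \qquad \Gamma(f,f)+\Gamma(f,f)^*=ff^* .
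\end{equation}
Let $u\in L^2(\bbR;\cH)$. Then $\Gamma(u,u)\in L^1(\bbR;\cB_2(\cH))$, so the Volterra equation
\begin{equation} \label{2.3}
W(x)=I_{\cH}+\e\int_{-\infty}^x dx'\,W(x')\Gamma(u(x'),u(x'))
\end{equation}
is uniquely solved by iteration in the Banach algebra $\bbC I_{\cH}+\cB_2(\cH)$. The solution is
invertible, and $(W^{-1})'=-\e\Gamma(u,u)W^{-1}$. We define
\begin{equation} \label{2.4}
F=\cT u, \quad F(x)=W(x)u(x).
\end{equation}
We write $\cS_\e$ for $\cT$ if $\Gamma=\Gamma_0$, with $\cS=\cS_1$, and we write $\cR$ for $\cT$
if $\Gamma=\Gamma_1$ and $\e=1$. For $\Gamma=\Gamma_0$ and $u=q$, the function
$\psi_1(x,\cdot)=W(x)^{-1}a$ is the first component of the Jost solution of the Lax system
\begin{equation*}
\partial_x\psi_1=-\e q\psi_2, \quad \partial_y\psi_2=\ol q\,\psi_1, \quad
\psi_1(-\infty,\cdot)=a, \quad \psi_2(\cdot,-\infty)=0 .
\end{equation*}

With any $F\in L^2(\bbR;\cH)$ we associate
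\begin{equation} \label{2.5}
N(x)=I_{\cH}+\e\int_{-\infty}^x dx'\,F(x')F(x')^*, \qquad
\bsF g=\int_{\bbR}dx\,g(x)F(x), \quad g\in L^2(\bbR).
\end{equation}
Then $\bsF$ is Hilbert--Schmidt and $N(\infty)=I_{\cH}+\e\bsF\bsF^*$. Let $\bsK_x$ be the trace
class operator in $L^2((-\infty,x))$ with integral kernel $(F(x'),F(x''))_{\cH}$.

\begin{lemma} \label{l2.2}
Assume Hypothesis \ref{h2.1}, and let $F=\cT u$ and $\rho(x)=\|u(x)\|_{\cH}^2$. Then
\begin{equation} \label{2.6}
WW^*=N, \qquad \rho=(F,N^{-1}F)_{\cH},
\end{equation}
and for $-\infty<x\leq\infty$,
\begin{gather}
{\det}_{L^2((-\infty,x))}(\bsI+\e\bsK_x)={\det}_{\cH}\big(W(x)W(x)^*\big)
=\exp\bigg(\e\int_{-\infty}^x dx'\,\rho(x')\bigg), \label{2.7} \\
\|W(x)^{\pm1}\|\leq e^{m(u)/2}. \label{2.8}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{2.2} and \eqref{2.3}, $(WW^*)'=\e Wuu^*W^*=\e FF^*$, which gives \eqref{2.6}. If
$\bsF_x$ is the restriction of $\bsF$ to $L^2((-\infty,x))$, then $\bsK_x=\bsF_x^*\bsF_x$ and
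$N(x)=I_{\cH}+\e\bsF_x\bsF_x^*$. This proves the first equality in \eqref{2.7}, which is the
separable case of \cite[Theorem 2.13]{CGPST14}. The second follows from
$(\ln\det_{\cH}N)'=\tr_{\cH}(N^{-1}N')=\e\rho$. All eigenvalues of $N(x)$ are positive and lie on
the same side of $1$. Hence they lie between $1$ and $\det_{\cH}N(x)$, and \eqref{2.8} follows.
\end{proof}

\begin{lemma} \label{l2.3}
Assume Hypothesis \ref{h2.1}. Put $\cD_1=L^2(\bbR;\cH)$ and
$\cD_{-1}=\{F\in\cD_1 \,|\, \|\bsF\|<1\}$. \\
$(i)$ $\cT$ is a $C^1$-diffeomorphism of $L^2(\bbR;\cH)$ onto $\cD_\e$. If $u$ and
$\widetilde u$ have mass at most $m$, then
\begin{equation} \label{2.9}
C_m^{-1}\|u-\widetilde u\|_2\leq\|\cT u-\cT\widetilde u\|_2\leq C_m\|u-\widetilde u\|_2 .
\end{equation}
$(ii)$ For $k=1,2$, $\cT$ restricts to a homeomorphism of $H^k(\bbR;\cH)$ onto
$\cD_\e\cap H^k(\bbR;\cH)$.
\end{lemma}

\begin{proof}
$(i)$ Lemma \ref{l2.2} shows that $N(\infty)$ is positive and invertible, so
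$\cT u\in\cD_\e$. If $F=\cT u$, then $V=W^{-1}$ solves
\begin{equation} \label{2.10}
V(x)=I_{\cH}-\e\int_{-\infty}^x dx'\,\Gamma\big(V(x')F(x'),V(x')F(x')\big)V(x'),
\end{equation}
and $u=VF$. Conversely, let $F\in\cD_\e$. The integrand in \eqref{2.10} is cubic in $V$, with
coefficients bounded by the integrable function $\|F\|_{\cH}^2$. Hence \eqref{2.10} has a unique
maximal solution in $\cB(\cH)$, and it is global unless it becomes unbounded. If it exists on
$(-\infty,x_0]$, apply Lemma \ref{l2.2} to the function $u$ that equals $VF$ there and vanishes
elsewhere. On this half-line $V=W^{-1}$ and $\cT u=F$, so that
\begin{equation*}
\|V\|^2=\|N^{-1}\|\leq\max\big(1,\|(I_{\cH}+\e\bsF\bsF^*)^{-1}\|\big).
\end{equation*}
Thus $V$ is global and bounded, and $VF$ is the only preimage of $F$.

Equations \eqref{2.3} and \eqref{2.10} are polynomial in the unknown and in $u$, respectively
$F$. Their linearizations in the unknown are Volterra equations with integrable coefficients,
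and hence are uniquely solvable among bounded continuous functions. By the implicit function
theorem, $W$ is a $C^1$ function of $u$ and $V$ is a $C^1$ function of $F$, in the supremum
norm. Subtracting the equations for two data and applying Gronwall's inequality together with
\eqref{2.8} gives \eqref{2.9}.

$(ii)$ Since $W^{\pm1}$ are absolutely continuous, $u$ is locally absolutely continuous if and
only if $F$ is. Differentiating $F=Wu$ once and twice gives
\begin{equation} \label{2.11}
p:=W^{-1}F'=u'+\e\Gamma(u,u)u, \qquad W^{-1}F''=p'+\e\Gamma(u,u)p .
\end{equation}
Recall that $H^1\subset L^2\cap L^\infty$. By $(i)$, the term $\Gamma(u,u)u\in L^2$ therefore
depends continuously on either one of $u\in H^1$ and $F\in H^1$. This proves the case $k=1$.
Since $u\mapsto\Gamma(u,u)u$ is continuous on $H^1$, the second identity in \eqref{2.11} gives
the case $k=2$.
\end{proof}

The definition of $\cS_\e$ singles out the variable $x$, but the transformation itself does not.

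\begin{lemma} \label{l2.4}
The map $\cS_\e$ commutes with $q\mapsto q^\top$, with complex conjugation, with the dilations
$q\mapsto\lambda q(\lambda\,\cdot)$, $\lambda>0$, and with multiplication by
$e^{i\theta_1(x)+i\theta_2(y)}$ for real measurable $\theta_1,\theta_2$. The map $\cR$ commutes
with multiplication by $e^{i\theta_1(x)}$.
\end{lemma}

\begin{proof}
Iteration of \eqref{2.3} gives, with $x_{n+1}=x$ and $y_0=y$,
\begin{equation} \label{2.12}
(\cS_\e q)(x,y)=\sum_{n=0}^\infty\e^n
\int_{\substack{x_1<\dots<x_{n+1}\\ y_0>\dots>y_n}} \prod_{k=1}^n dx_k\,dy_k\;
\prod_{k=0}^n q(x_{k+1},y_k)\prod_{k=1}^n\ol{q(x_k,y_k)} .
\end{equation}
With $q$ replaced by $|q|$, the $n$th term has $L^2$ norm at most $\|q\|_2^{2n+1}/n!$, so the
expansion converges absolutely almost everywhere. The relabeling
$x_k\leftrightarrow y_{n+1-k}$ proves the assertion about $q^\top$. The other assertions about
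$\cS_\e$ can be read off from \eqref{2.12}. The last one holds because $\Gamma_1(u,u)$ is
unchanged by a phase.
\end{proof}

In particular, $\cS_\e$ is a homeomorphism of $H^k(\bbR^2)$ onto $\cD_\e\cap H^k(\bbR^2)$ for
$k=1,2$. For $q\in H^1(\bbR^2)$ we put
\begin{equation} \label{2.13}
s_1=\int_{-\infty}^y dy'\,|q(x,y')|^2, \quad s_2=\int_{-\infty}^x dx'\,|q(x',y)|^2, \quad
\cN(q)=2\e(\partial_xs_1+\partial_ys_2)q .
\end{equation}
Since $|\partial_xs_1|\leq2\|q(x)\|_{\cH}\|q'(x)\|_{\cH}$, the cubic map $\cN$ is continuous from
$H^1(\bbR^2)$ to $L^2(\bbR^2)$. For $u\in H^1(\bbR;\cH)$ we introduce the self-adjoint operators
\begin{equation} \label{2.14}
Y_u(x)=\frac14\int_{-\infty}^x dx'\,(\rho'P-\rho P')(x'), \qquad P=uu^*, \quad
\rho=\|u\|_{\cH}^2 .
\end{equation}

\begin{lemma} \label{l2.5}
Let $u\in H^2(\bbR;\cH)$, and define $s_1$ by \eqref{2.13} with $q=u$. Then
\begin{align}
d\cS_\e(u)\big[iu''+2i\e(\partial_xs_1)u\big]&=i(\cS_\e u)'', \label{2.15} \\
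d\cR(u)\big[iu''+i\big(\rho'+\tfrac14\rho^2+Y_u\big)u\big]&=i(\cR u)'' . \label{2.16}
\end{align}
\end{lemma}

\begin{proof}
Regard $u$, $W$, and $N$ as functions of $F$. Let a dot denote the derivative in the direction
$\dot F=iF''$, and put $Z=W^{-1}\dot W$. From \eqref{2.5} one finds
$\dot N=i\e(F'F^*-F(F')^*)$. Differentiating $WW^*=N$ and $F=Wu$, and using \eqref{2.11}, gives
\begin{equation} \label{2.17}
Z+Z^*=i\e(pu^*-up^*), \qquad \dot u=i\big(p'+\e\Gamma(u,u)p\big)-Zu .
\end{equation}

Suppose $\Gamma=\Gamma_0$. The Hilbert--Schmidt operators whose kernels vanish for $y'>y$ form a
closed algebra. It contains $W^{\pm1}-I_{\cH}$, and therefore $Z$. So the first identity in
\eqref{2.17} determines $Z$, namely, $Z=i\e(\Gamma_0(p,u)-\Gamma_0(u,p))$. Consequently,
\begin{equation*}
-i\dot u=p'-\e s_1p+2\e u\int_{-\infty}^y dy'\,\Re(\ol u\,p).
\end{equation*}
Here $p=u'+\e s_1u$. The first two terms add up to $u''+\e(\partial_xs_1)u-s_1^2u$, and the last
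one equals $\e(\partial_xs_1)u+s_1^2u$. This proves \eqref{2.15}.

Suppose $\Gamma=\Gamma_1$ and $\e=1$. Then $p=u'+\frac12\rho u$. By \eqref{2.17},
$Z=\frac i2D-iY$, where $D=u'u^*-u(u')^*$, $Y=Y^*$, and $Y(-\infty)=0$. Differentiating
$W'=\frac12WP$ gives $Z'=\frac12[Z,P]+\frac12\dot P$. The skew-adjoint part of this equation
reads
\begin{equation*}
Y'=-\tfrac14[D,P]=\tfrac14(\rho'P-\rho P'),
\end{equation*}
so $Y=Y_u$. It remains to insert into \eqref{2.17} the identities
\begin{gather*}
p'=u''+\tfrac12\rho'u+\tfrac12\rho u', \qquad
\Gamma_1(u,u)p=\tfrac12(u,u')_{\cH}u+\tfrac14\rho^2u, \\
Du=\rho u'-(u',u)_{\cH}u .
\end{gather*}
The terms $\rho u'$ cancel, and \eqref{2.16} results.
\end{proof}

We can now prove the main result of this section.

\begin{theorem} \label{t2.6}
Let $v_1,v_2\in C(J;L^2(\bbR))$ be real-valued, and put $v=v_1(t,x)+v_2(t,y)$. \\
$(i)$ Let $q\in C(J;H^1(\bbR^2))$ and $F=\cS_\e q$. Then
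\begin{equation*}
iq_t+\Delta q+\cN(q)+vq=0 \quad\text{if and only if}\quad iF_t+\Delta F+vF=0 .
\end{equation*}
$(ii)$ Let $u\in C(J;H^1(\bbR;\cH))$ and $G=\cR u$. Then
\begin{equation*}
iu_t+u''+\big(\rho'+\tfrac14\rho^2+Y_u+v_1\big)u=0 \quad\text{if and only if}\quad
iG_t+G''+v_1G=0 .
\end{equation*}
\end{theorem}

\begin{proof}
$(i)$ First let $q$, or equivalently $F$, lie in $C^1(J;L^2)\cap C(J;H^2)$. The chain rule,
\eqref{2.15}, and the transposed version of \eqref{2.15} give
\begin{equation} \label{2.18}
(\partial_t-i\Delta)F=d\cS_\e(q)\big[(\partial_t-i\Delta)q-i\cN(q)\big].
\end{equation}
Now assume one of the two equations in $(i)$. Then $(\partial_t-i\Delta)q$, respectively
$(\partial_t-i\Delta)F$, belongs to $C(J;L^2)$. Mollify that function in space, and define the
other one through $\cS_\e^{\pm1}$. This is possible on compact time intervals because $\cD_\e$
is open. By Lemma \ref{l2.3} both approximations converge in $H^1$, locally uniformly in $t$.
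Since $\cN$, $d\cS_\e$, and $(d\cS_\e)^{-1}$ are continuous, \eqref{2.18} holds in the limit,
with all terms in $C(J;L^2)$.

The products $vq$ and $vF$ lie in $L^2$. Differentiating $\cS_\e(e^{i\tau v}q)=e^{i\tau v}F$ at
$\tau=0$ gives $d\cS_\e(q)[ivq]=ivF$. Subtract this from \eqref{2.18} and use the invertibility
of $d\cS_\e(q)$.

$(ii)$ The map $u\mapsto(\rho'+\frac14\rho^2+Y_u)u$ is continuous from $H^1$ to $L^2$. Hence the
same argument applies, with \eqref{2.16} in place of \eqref{2.15}.
\end{proof}

Up to normalization, $\cS_\e q$ is the scattering datum of the nonstationary Dirac system. Its
inversion by triangular factorization is due to Nizhnik \cite{Ni88}, and the linearization in
Theorem \ref{t2.6}\,$(i)$ is known for smooth solutions \cite{NP82}, \cite{FS90}. We claim no
novelty for these facts. For scalar $u$, the map $\cR$ is the substitution that linearizes the
Eckhaus equation \cite{CD87}. Its vector-valued form, and its use together with $\cS$, appear to
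be new.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Nonlinear Lieb--Thirring Inequality} \label{s3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The aim of this section is to show that the energy is coercive as long as $\ell<\sqrt3\,\pi$.
With the convention \eqref{ham}, the Hamiltonian of \eqref{DS} is $E_1+E_2$, where
\begin{equation} \label{3.1}
E_1(q)=\int_{\bbR^2}dx\,dy\,\big[|q_x|^2+(\partial_x|q|^2)(\partial_y^{-1}|q|^2)\big], \qquad
E_2(q)=E_1(q^\top).
\end{equation}
We also need the one-dimensional energy
\begin{equation} \label{3.2}
E(u)=\int_{\bbR}dx\,\big[\|u'\|_{\cH}^2-\tfrac1{12}\|u\|_{\cH}^6\big].
\end{equation}

\begin{hypothesis} \label{h3.1}
Let $\e=1$ and $0\neq F\in H^1(\bbR;\cH)$. Define $N$ by \eqref{2.5}, and put
\begin{equation} \label{3.3}
\rho=(F,N^{-1}F)_{\cH}, \qquad K=(F',N^{-1}F')_{\cH}, \qquad \ell=\ln\|N(\infty)\| .
\end{equation}
\end{hypothesis}

The quantities \eqref{3.3} do not change if $F(x)$ is replaced by $UF(x)$, where $U$ is a fixed
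unitary operator in $\cH$.

\begin{lemma} \label{l3.2}
Assume Hypothesis \ref{h3.1}. Let $U$ be unitary in $\cH$, and put $q=\cS^{-1}F$ and
$u=\cR^{-1}(UF)$. Then $\|q(x)\|_{\cH}^2=\|u(x)\|_{\cH}^2=\rho(x)$, and
\begin{equation} \label{3.4}
\int_{\bbR}dx\,K=\|u'\|_2^2+\frac14\int_{\bbR}dx\,\rho^3, \qquad E_1(q)=E(u).
\end{equation}
Moreover, each of $\|q_x\|_2$ and $\|u'\|_2$ is at most $1+2m(q)$ times the other.
\end{lemma}

\begin{proof}
The first assertion is \eqref{2.6}. By \eqref{2.6} and \eqref{2.11},
\begin{equation} \label{3.5}
K=\|q'+s_1q\|_{\cH}^2=\|u'+\tfrac12\rho u\|_{\cH}^2 .
\end{equation}
Expand both squares. Since $\|s_1q\|_{\cH}^2=\frac13\rho^3$, $\int dx\,\rho\rho'=0$, and
$\partial_y^{-1}|q|^2=s_1-\frac12\rho$, the integral of $K$ equals both
$E_1(q)+\frac13\int dx\,\rho^3$ and $\|u'\|_2^2+\frac14\int dx\,\rho^3$. This proves \eqref{3.4}.
Every $f\in H^1(\bbR;\cH)$ satisfies $\|f(x)\|_{\cH}^2\leq\|f\|_2\|f'\|_2$, and therefore
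\begin{equation} \label{3.6}
\int_{\bbR}dx\,\|f\|_{\cH}^6\leq m(f)^2\|f'\|_2^2 .
\end{equation}
By \eqref{3.5}, $\|q_x\|_2$ and $\|u'\|_2$ differ by at most $2(\int dx\,\rho^3)^{1/2}$. Now apply
\eqref{3.6} to $f=q$ and to $f=u$.
\end{proof}

\begin{theorem} \label{t3.3}
Assume Hypothesis \ref{h3.1}. Then
\begin{equation} \label{LT}
\int_{\bbR}dx\,(F',N^{-1}F')_{\cH}\geq\frac14\Big(1+\frac{\pi^2}{\ell^2}\Big)
\int_{\bbR}dx\,(F,N^{-1}F)_{\cH}^3 .
\end{equation}
Consequently, in the notation of Lemma \ref{l3.2},
\begin{equation} \label{3.8}
E_1(q)=E(u)\geq\Big(1-\frac{\ell^2}{3\pi^2}\Big)\|u'\|_2^2 .
\end{equation}
\end{theorem}

\begin{proof}
Both integrals in \eqref{LT} are continuous on $H^1(\bbR;\cH)$. Composing $F$ with an orthogonal
projection in $\cH$ does not increase $\ell$. We may therefore assume $\dim(\cH)<\infty$.

For fixed $x$, let $n_i=e^{\lambda_i}$ be the eigenvalues of $N(x)$, so that
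$0\leq\lambda_i\leq\ell$. Let $F_i$ and $F_i'$ be the coordinates of $F(x)$ and $F'(x)$ in a
corresponding orthonormal eigenbasis, and put $w_i=|F_i|^2/n_i$. Then $\rho=\sum_iw_i$ and
$K=\sum_i|F_i'|^2/n_i$. Fix $\delta>0$, let $\alpha=\pi/(\ell+\delta)$, and define
\begin{equation} \label{3.9}
\theta_{il}=\frac\alpha2(\lambda_i+\lambda_l+\delta), \quad
k_{il}=\frac14+\frac\alpha4\cot\theta_{il}, \quad
\Psi(x)=\sum_{i,l}k_{il}w_iw_l .
\end{equation}
The angles $\theta_{il}$ stay in a compact subset of $(0,\pi)$. Hence $\Psi(\pm\infty)=0$.

We compute $\Psi'$. If $a$ is a real polynomial, then $N'=FF^*$ implies
\begin{equation} \label{3.10}
\frac d{dx}(F,a(N)F)_{\cH}=2\Re\sum_ia(n_i)\ol{F_i'}F_i
+\sum_{i,j}\frac{a(n_i)-a(n_j)}{n_i-n_j}|F_i|^2|F_j|^2 ,
\end{equation}
as one checks on monomials. Here and below, expressions at coinciding eigenvalues are defined by
continuity. Together with the product rule, \eqref{3.10} gives the derivative of
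$\sum_{i,l}b(n_i,n_l)|F_i|^2|F_l|^2$ for every real polynomial $b$ in two variables. The
resulting formula involves only $b$ and its first divided differences. In integrated form it
therefore extends, by approximation in $C^1([1,e^\ell]^2)$, to every smooth $b$. We apply it to
$b(n_i,n_l)=k_{il}/(n_in_l)$. With $h_i=\sum_lk_{il}w_l$, we find that $\Psi$ is absolutely
continuous and
\begin{equation} \label{3.11}
\Psi'=4\Re\sum_i\frac{h_i}{n_i}\ol{F_i'}F_i
+2\sum_{i,j,l}\frac{k_{il}n_j-k_{jl}n_i}{n_i-n_j}\,w_iw_jw_l .
\end{equation}

The first term on the right is at most
\begin{equation*}
K+4\sum_lh_l^2w_l=K+4\sum_{i,j,l}k_{il}k_{jl}w_iw_jw_l .
\end{equation*}
In the second term, put $d=(\lambda_i-\lambda_j)/2$ and note that
\begin{equation*}
2\,\frac{k_{il}n_j-k_{jl}n_i}{n_i-n_j}=(k_{il}-k_{jl})\coth d-(k_{il}+k_{jl}).
\end{equation*}
Thus $\Psi'\leq K+\sum_{i,j,l}T_{ijl}w_iw_jw_l$, where
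\begin{align}
T_{ijl}&=(k_{il}-k_{jl})\coth d+4\big(k_{il}-\tfrac14\big)\big(k_{jl}-\tfrac14\big)-\tfrac14
\notag \\
&=-\frac{1+\alpha^2}4+\frac{\alpha^2}4\cdot
\frac{\cos(\alpha d)-\alpha^{-1}\sin(\alpha d)\coth d}{\sin\theta_{il}\,\sin\theta_{jl}} .
\label{3.12}
\end{align}
The last equality uses $\theta_{il}-\theta_{jl}=\alpha d$ and the addition formulas. Since
$|\alpha d|<\pi/2$ and $d\coth d\geq1$, one has
\begin{equation*}
\alpha^{-1}\sin(\alpha d)\coth d\geq\frac{\sin(\alpha d)}{\alpha d}\geq\cos(\alpha d).
\end{equation*}
So the last term in \eqref{3.12} is nonpositive, and
$\Psi'\leq K-\frac14(1+\alpha^2)\rho^3$. Integrating over $\bbR$ and letting
$\delta\downarrow0$ proves \eqref{LT}.

By \eqref{3.4}, inequality \eqref{LT} says that
$\int dx\,\rho^3\leq4\ell^2\pi^{-2}\|u'\|_2^2$. Inserting this in \eqref{3.2} gives \eqref{3.8}.
\end{proof}

\begin{remark} \label{r3.4}
Let $F=\tau(f_1,\dots,f_n)$ with $f_j$ orthonormal in $L^2(\bbR)$. As $\tau\downarrow0$,
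\eqref{LT} becomes
\begin{equation*}
\sum_j\|f_j'\|_2^2\geq\frac{\pi^2}4\int_{\bbR}dx\,\Big(\sum_j|f_j|^2\Big)^3 ,
\end{equation*}
the sharp one-dimensional Lieb--Thirring inequality recently proved by Read and Schulz
\cite{RS26}. The idea of working with the accumulated mass is due to Benguria and Loss
\cite{BL04}, and its matrix version to \cite{RS26}. The proof above adapts that idea to the
weight $N^{-1}$. $\Diamond$
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global Existence and Blow-Up for the Hamiltonian Problem} \label{s4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first reduce the Hamiltonian problem to two independent copies of the equation
\begin{equation} \label{vNLS}
iu_t+u''+\big(\tfrac14\|u\|_{\cH}^4+Y_u\big)u=0, \qquad u(t)\in H^1(\bbR;\cH),
\end{equation}
which has no loss of derivatives. The threshold is then obtained in Theorems \ref{t4.5} and
\ref{t4.6}. Throughout this section we work in the following setting.

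\begin{hypothesis} \label{h4.1}
Equation \eqref{DS} is taken with $\e=1$ and the convention \eqref{ham}, and
$0\neq q_0\in H^1(\bbR^2)$. The operator $\bsF$ in \eqref{ell} is the one associated with
$\cS q$.
\end{hypothesis}

\begin{lemma} \label{l4.2}
For $u_0\in H^1(\bbR;\cH)$, equation \eqref{vNLS} has a unique maximal solution
$u\in C(J;H^1)$, which depends continuously on $u_0$. The quantities $m(u)$ and $E(u)$ are
conserved, and $\|u'(t)\|_2\to\infty$ at every finite endpoint of $J$. If $u_0$ lies in $H^2$ or
in $\Sigma$, then $u$ is continuous on $J$ with values in that space. In the latter case,
\begin{equation} \label{4.2}
\frac{d^2}{dt^2}\int_{\bbR}dx\,x^2\|u\|_{\cH}^2=8E(u).
\end{equation}
\end{lemma}

\begin{proof}
Put $B=\frac14\rho^2+Y_u$. By \eqref{2.14}, $B\in L^\infty$ and $B'\in L^2$, with norms bounded
by $C\|u\|_{H^1}^4$. Hence $u\mapsto Bu$ is a bounded quintic map of $H^1$ into itself. One
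also has
\begin{equation*}
\|xBu\|_2\leq C\|u\|_{H^1}^4\|xu\|_2, \qquad \|Bu\|_{H^2}\leq C\|u\|_{H^1}^4\|u\|_{H^2},
\end{equation*}
where the second bound uses $\|u'\|_{L^\infty}\leq C\|u\|_{H^2}$. The contraction principle,
applied to Duhamel's formula, gives existence, uniqueness, continuous dependence, and divergence
of the $H^1$ norm at finite endpoints. Gronwall's inequality gives persistence in $H^2$ and in
$\Sigma$.

Since $B$ is self-adjoint, $\rho_t=-j'$ with $j=2\Im(u,u')_{\cH}$, and the mass is conserved. From
\eqref{2.14} one computes
\begin{equation*}
Y_u'u=\tfrac14\rho\big[(u,u')_{\cH}u-\rho u'\big].
\end{equation*}
Therefore $(u,Y_u'u)_{\cH}=0$, and $(u',Y_u'u)_{\cH}$ is real. As $Bu\in C(J;H^1)$ and
$\rho\in C(J;H^1)\cap C^1(J;H^{-1})$, it follows that
\begin{equation*}
\frac d{dt}\|u'\|_2^2=-2\Im\int_{\bbR}dx\,(u',B'u)_{\cH}=\frac14\int_{\bbR}dx\,(\rho^2)'j
=\frac1{12}\frac d{dt}\int_{\bbR}dx\,\rho^3 .
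\end{equation*}
So $E(u)$ is conserved. If $u_0\in\Sigma$, then $Bu\in C(J;\Sigma)$, and the usual commutator
identities give $\frac d{dt}\int dx\,x^2\rho=2\int dx\,xj$ and
\begin{equation*}
\frac d{dt}\int_{\bbR}dx\,xj=4\|u'\|_2^2+2\int_{\bbR}dx\,x(u,B'u)_{\cH}
=4\|u'\|_2^2+\int_{\bbR}dx\,x\rho^2\rho'=4E(u). \qedhere
\end{equation*}
\end{proof}

\begin{theorem} \label{t4.3}
Assume Hypothesis \ref{h4.1}. Then \eqref{DS} has a unique maximal solution
$q\in C(J;H^1(\bbR^2))$ with $q(0)=q_0$, and it depends continuously on $q_0$. The quantities
$m$, $E_1$, $E_2$, and all singular values of $\bsF$ are conserved. At a finite endpoint of $J$,
one of $\|q_x\|_2$ and $\|q_y\|_2$ tends to infinity. If $q_0$ lies in $H^2$ or in $\Sigma$, then
$q$ is continuous on $J$ with values in that space. In the latter case,
\begin{equation} \label{4.3}
\frac{d^2}{dt^2}\|xq\|_2^2=8E_1(q), \qquad \frac{d^2}{dt^2}\|yq\|_2^2=8E_2(q).
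\end{equation}
\end{theorem}

\begin{proof}
Let $\rho[F]$ denote the function $\rho$ in \eqref{3.3}. If $F=\cS q$, then Lemmas \ref{l2.2} and
\ref{l2.4} give $\int dy\,|q|^2=\rho[F]$ and $\int dx\,|q|^2=\rho[F^\top]$. Hence the
nonlinearity in \eqref{DS} equals $\cN(q)-(\rho[F]'(x)+\rho[F^\top]'(y))q$. By
Theorem \ref{t2.6}\,$(i)$, for functions in $C(J;H^1)$, equation \eqref{DS} is equivalent to
\begin{equation} \label{4.4}
iF_t+\Delta F-\big(\rho[F]'(x)+\rho[F^\top]'(y)\big)F=0 .
\end{equation}
By Theorem \ref{t2.6}\,$(ii)$ with $v_1=-\rho'$, equation \eqref{vNLS} is equivalent to
\begin{equation} \label{4.5}
iG_t+G''-\rho[G]'G=0, \qquad G=\cR u .
\end{equation}

Put $F_0=\cS q_0$. Let $u_1$ and $u_2$ be the maximal solutions of \eqref{vNLS} with data
$\cR^{-1}F_0$ and $\cR^{-1}(F_0^\top)$, and let $J$ be the intersection of their intervals of
existence. Put $G_j=\cR u_j$, and let $U_j(t)$ be the unitary propagator of Lemma \ref{lA.1} for
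the potential $v_j=-\rho[G_j]'$. Then $G_1=(U_1\otimes I)F_0$ and
$G_2=(U_2\otimes I)F_0^\top$. Therefore the function $F=(U_1\otimes U_2)F_0$ satisfies
\begin{equation} \label{4.6}
F=(I\otimes U_2)G_1, \qquad F^\top=(I\otimes U_1)G_2 .
\end{equation}
It follows that $F\in C(J;H^1(\bbR^2))$. By the unitary invariance of \eqref{3.3}, it also
follows that $\rho[F]=\rho[G_1]$ and $\rho[F^\top]=\rho[G_2]$. Thus $F$ solves \eqref{4.4}, and
$q=\cS^{-1}F$ solves \eqref{DS}.

Conversely, let $F$ be any solution of \eqref{4.4} with datum $F_0$ that is continuous in $H^1$.
Let $U_1$ and $U_2$ be the propagators for the potentials $-\rho[F]'$ and $-\rho[F^\top]'$. By
Lemma \ref{lA.1}, $F=(U_1\otimes U_2)F_0$. The functions $G_j$ defined by \eqref{4.6} are then
continuous in $H^1(\bbR;\cH)$ and solve \eqref{4.5}. By Lemma \ref{l4.2} they are the functions
constructed above. This proves uniqueness, and it shows that $J$ is maximal.

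The passage from $F_0$ to $F(t)$ multiplies $\bsF$ on both sides by unitary operators, so the
singular values are conserved. By \eqref{4.6}, Lemma \ref{l3.2} applies to the pairs $(q,u_1)$
and $(q^\top,u_2)$. The statements about $m$, $E_j$, finite endpoints, $\Sigma$, and \eqref{4.3}
therefore follow from Lemma \ref{l4.2}. Continuous dependence and persistence in $H^2$ follow
from \eqref{4.6} and Lemmas \ref{l2.3}, \ref{l4.2}, and \ref{lA.1}.
\end{proof}

By \eqref{2.7}, $\ell(q)=m(q)>0$ holds exactly when $\bsF$ has rank one. In this case the
solution can be written down.

\begin{lemma} \label{l4.4}
Let $\phi_1,\phi_2\in C(J;H^1(\bbR))$ be solutions of \eqref{NLS} with the same mass $m>0$. Then
$q=q[\phi_1,\phi_2]$ solves the Hamiltonian problem, $m(q)=\ell(q)=m$, and
$E_j(q)=E(\phi_j)$. Every $q_0\in H^1(\bbR^2)$ with $\ell(q_0)=m(q_0)>0$ has the form
\eqref{rank1} with $\phi_1,\phi_2\in H^1(\bbR)$.
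\end{lemma}

\begin{proof}
Put $f_j=e^{\mu_j/2}\phi_j$, so that $\int_{-\infty}^x dx'\,|f_j|^2=e^{\mu_j(x)}-1$. If $u=\phi_jh$
with a unit vector $h\in\cH$, then $Y_u=0$. Moreover, \eqref{2.3} with $\Gamma=\Gamma_1$ is
solved by $W=I_{\cH}+(e^{\mu_j/2}-1)hh^*$. Hence $\cR u=f_jh$ and $\rho[f_jh]=|\phi_j|^2$. By
\eqref{4.5}, $i\partial_tf_j+f_j''=(|\phi_j|^2)'f_j$. Thus
\begin{equation} \label{4.7}
F=(e^m-1)^{-1/2}f_1(x)f_2(y)
\end{equation}
solves \eqref{4.4}.

To invert $\cS$ on a product $f(x)g(y)$, put
\begin{equation*}
a(x)=\int_{-\infty}^x dx'\,|f|^2, \quad b(y)=\int_{-\infty}^y dy'\,|g|^2, \quad
w=\frac g{1+ab}, \quad q=fw .
\end{equation*}
Then $\int_{-\infty}^y dy'\,|w|^2=b/(1+ab)$, and therefore $w'=-\Gamma_0(q,q)w$. So $W(x)w(x)$ is
constant, and equal to $g$, for the Jost solution $W$ of $q$. This shows that $\cS q=fg$. Applied
to \eqref{4.7}, it gives \eqref{rank1}. The values of $m$, $\ell$, and $E_j$ follow from
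\eqref{2.7} and \eqref{3.4}.

Finally, let $F\in H^1(\bbR^2)$ have rank one, and put $m=\ln(1+\|F\|_2^2)$. Then $F$ has the
form \eqref{4.7} with $f_j\in H^1(\bbR)$ and $\|f_j\|_2^2=e^m-1$. Take
$\phi_j=f_j\big(1+\int_{-\infty}^x dx'\,|f_j|^2\big)^{-1/2}$.
\end{proof}

We come to the principal results of the paper.

\begin{theorem} \label{t4.5}
Assume Hypothesis \ref{h4.1} and $\ell(q_0)<\sqrt3\,\pi$. The latter holds, in particular, if
$m(q_0)<\sqrt3\,\pi$. Then the following assertions hold. \\
$(i)$ The solution $q$ is global, and $\sup_{t\in\bbR}\|q(t)\|_{H^1}<\infty$. \\
$(ii)$ If $q_0\in\Sigma$, then $e^{-it\Delta}q(t)$ converges in $\Sigma$ as $t\to\pm\infty$. \\
$(iii)$ If $q_0$ is a Schwartz function, then $\|q(t)\|_{L^\infty}\leq C(1+|t|)^{-1}$.
\end{theorem}

\begin{proof}
By Theorem \ref{t4.3}, $\ell$, $m$, and $E_1$ are conserved. Lemma \ref{l3.2} and \eqref{3.8} give
\begin{equation} \label{4.8}
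\|q_x(t)\|_2^2\leq(1+2m)^2\Big(1-\frac{\ell^2}{3\pi^2}\Big)^{-1}E_1(q_0), \quad t\in J .
\end{equation}
Since $\ell(q^\top)=\ell(q)$, the analogous bound holds for $q_y$. This proves $(i)$.

Let $q_0\in\Sigma$, and let $\widetilde q$ be the pseudoconformal transform \eqref{A.3} of $q$.
The operators $\partial_x\partial_y^{-1}$ and $\partial_y\partial_x^{-1}$ commute with the
dilations $X\mapsto\lambda X$. Hence, by \eqref{A.4}, $\widetilde q\in C([0,1);\Sigma)$ solves
\eqref{DS} with datum $e^{-i|X|^2/4}q_0$. By Lemma \ref{l2.4} this datum has the same value of
$\ell$ as $q_0$. So $(i)$ and Theorem \ref{t4.3} show that $\widetilde q$ extends to an element
of $C([0,1];\Sigma)$. The second identity in \eqref{A.4} now proves $(ii)$ for $t\to+\infty$.

If $q_0$ is a Schwartz function, then $\widetilde q\in C([0,1];H^2)$, so $\widetilde q$ is bounded.
By \eqref{A.3} this is $(iii)$ for $t\geq0$. Negative times are covered by the symmetry
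$q(t)\mapsto\ol{q(-t)}$, which preserves $\ell$.
\end{proof}

\begin{theorem} \label{t4.6}
Assume Hypothesis \ref{h4.1}, and let $Q$ be given by \eqref{Q}. \\
$(i)$ If $q_0\in\Sigma$, then $\|q(t)\|_{L^\infty}\to\infty$ at every finite endpoint of $J$. If,
in addition, $E_1(q_0)<0$ or $E_2(q_0)<0$, then $J$ is bounded. \\
$(ii)$ $Q$ is a positive Schwartz function with $Q\leq Ce^{-|x|-|y|}$ and
$m(Q)=\ell(Q)=\sqrt3\,\pi$, and $e^{2it}Q$ solves \eqref{DS}. The solution with datum
$\lambda Q$ is global and scatters if $0<\lambda<1$. It blows up in finite time, in both time
directions, if $\lambda>1$. \\
$(iii)$ For every $L\geq\sqrt3\,\pi$ there is a Schwartz datum with $m=\ell=L$ whose solution
blows up in finite time. \\
$(iv)$ If $m(q_0)=\sqrt3\,\pi$ and $q$ is not global, then $q=q[\phi_1,\phi_2]$ for two $H^1$
solutions of \eqref{NLS} of mass $\sqrt3\,\pi$, at least one of which blows up.
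\end{theorem}

\begin{proof}
$(i)$ By \eqref{4.3}, $\|xq\|_2^2$ and $\|yq\|_2^2$ are polynomials in $t$ of degree at most two,
with coefficients $4E_1$ and $4E_2$ in front of $t^2$. They are nonnegative on $J$, which proves
the second assertion. They are also bounded near a finite endpoint $T$ of $J$. Suppose, say, that
$\|q_x\|_2\to\infty$ at $T$. Split $\rho=\int dy\,|q|^2$ into the contributions $\rho_{\rm in}$ of
$|y|\leq R$ and $\rho_{\rm out}$ of $|y|>R$. Near $T$, \eqref{3.6} and the bound on $\|yq\|_2$ give
\begin{equation*}
\int_{\bbR}dx\,\rho_{\rm in}^3\leq4R^2m\|q\|_{L^\infty}^4, \qquad
\int_{\bbR}dx\,\rho_{\rm out}^3\leq CR^{-4}\|q_x\|_2^2 .
\end{equation*}
By Lemma \ref{l3.2}, $\|q_x\|_2^2\leq(1+2m)^2\big(E_1+\frac1{12}\int dx\,\rho^3\big)$. For a
sufficiently large fixed $R$ we obtain $\|q_x\|_2^2\leq C(1+\|q\|_{L^\infty}^4)$, and the first
assertion follows.

$(ii)$ One checks that $\phi_*''-\phi_*+\frac14\phi_*^5=0$ and
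$\|\phi_*\|_2^2=\sqrt3\,\pi$. So $e^{it}\phi_*$ solves \eqref{NLS}, and the statements about $Q$
follow from \eqref{rank1} and Lemma \ref{l4.4}. For $0<\lambda<1$, Theorem \ref{t4.5} applies.
By \eqref{4.3}, $E_1(Q)=0$. Hence \eqref{3.1} gives
$E_1(\lambda Q)=\lambda^2(1-\lambda^2)\|Q_x\|_2^2$, and $(i)$ applies for $\lambda>1$.

$(iii)$ For $L=\sqrt3\,\pi$, take the transform \eqref{A.3} of $e^{2it}Q$, which blows up at time
$1$. For larger $L$, take $q_0=q[c\phi_*,c\phi_*]$ with $c^2=L/(\sqrt3\,\pi)$. Since
$E(\phi_*)=E_1(Q)=0$, Lemma \ref{l4.4} gives $E_1(q_0)=c^2(1-c^4)\|\phi_*'\|_2^2<0$.

$(iv)$ By Theorem \ref{t4.5} and \eqref{ell}, $\ell(q_0)=m(q_0)$. So $q_0$ has the form
\eqref{rank1}, and the functions $u_j$ in the proof of Theorem \ref{t4.3} are solutions $\phi_j$
of \eqref{NLS} times fixed unit vectors. The claim follows from Lemma \ref{l4.4} and uniqueness.
\end{proof}

Merle \cite{Me93} proved that an $H^1$ solution of \eqref{NLS} of mass $\sqrt3\,\pi$ that blows up
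in finite time is, up to the symmetries of the equation, the pseudoconformal transform of
$e^{it}\phi_*$. So the collapsing factor in part $(iv)$ is explicit. The use of a sharp
inequality to obtain a threshold, and of the virial identity to obtain blow-up, follows
Weinstein \cite{We83} and Glassey \cite{Gl77}. Explicit solutions of the Hamiltonian problem
were constructed by B\"acklund transformations in \cite{Pe94} (see also \cite{BPS93}), and we
make no claim of priority for the formula \eqref{Q} itself.

\begin{remark} \label{r4.7}
$(i)$ The condition $\ell<\sqrt3\,\pi$ can often be checked without computing $\cS q_0$. Let $\bsA$
be the integral operator with kernel $|q_0|$, and suppose $\|\bsA\|<1$. Dropping the ordering
constraints in \eqref{2.12} shows that $|\cS q_0|$ is dominated by the kernel of
$\sum_n(\bsA\bsA^*)^n\bsA$. Hence $\|\bsF\|\leq\|\bsA\|/(1-\|\bsA\|^2)$. For the Gaussians
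\begin{equation*}
q_0=\tfrac14\exp\big(-(x-y)^2-\delta^2(x+y)^2\big), \quad \delta>0,
\end{equation*}
Schur's test gives $\|\bsA\|<1/2$, and thus $\ell(q_0)<\ln2$. All these solutions are global and
scatter, although their mass $\pi/(64\delta)$ is arbitrarily large. \\
$(ii)$ We do not prove scattering for the Hamiltonian problem without the assumption of finite
variance, and we do not classify the solutions with $\ell>\sqrt3\,\pi$. $\Diamond$
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Scattering in the Critical Space for the Radiation Problem} \label{s5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this last section we show that the threshold of Section \ref{s4} is caused entirely by the
choice of antiderivatives. With the convention \eqref{rad}, the nonlinearity in \eqref{DS} is
$\cN(q)$. The group $e^{it\Delta}$ preserves the singular values of $\bsF$, and hence the set
$\cD_\e$. We may therefore define
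\begin{equation} \label{5.1}
\Phi_t=\cS_\e^{-1}\circ e^{it\Delta}\circ\cS_\e \quad\text{on } L^2(\bbR^2).
\end{equation}
Let $(\cF_\pm f)(X)=\widehat f(\pm X)$, where $\widehat f$ is the unitary Fourier transform. The
maps $\cF_\pm$ preserve the singular values as well.

\begin{theorem} \label{t5.1}
Consider \eqref{DS} with $\e=\pm1$ and the convention \eqref{rad}. \\
$(i)$ If $q_0\in H^1(\bbR^2)$, then on every interval $J$ the function $\Phi_tq_0$ is the unique
solution in $C(J;H^1)$ with datum $q_0$. \\
$(ii)$ $\Phi$ is a jointly continuous, mass-preserving flow on $L^2(\bbR^2)$. For data of mass at
most $m$,
\begin{equation} \label{5.2}
\sup_{t\in\bbR}\|\Phi_tq_0-\Phi_t\widetilde q_0\|_2\leq C_m\|q_0-\widetilde q_0\|_2, \qquad
\|\Phi_tq_0\|_{L^4(\bbR\times\bbR^2)}\leq C_m\|q_0\|_2 .
\end{equation}
In particular, $\Phi$ is the only continuous extension to $L^2$ of the solution map in $(i)$. \\
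$(iii)$ For every $q_0\in L^2(\bbR^2)$,
\begin{equation} \label{5.3}
\lim_{t\to\pm\infty}\|\Phi_tq_0-e^{it\Delta}q_\pm\|_2=0, \qquad
q_\pm=\cF_\pm^{-1}\cS_\e^{-1}\cF_\pm\cS_\e q_0 ,
\end{equation}
and the maps $q_0\mapsto q_\pm$ are mass-preserving homeomorphisms of $L^2(\bbR^2)$.
\end{theorem}

\begin{proof}
Part $(i)$ is Theorem \ref{t2.6}\,$(i)$ with $v=0$. By \eqref{2.7}, the mass of $\cS_\e^{-1}F$
depends only on the singular values of $\bsF$. Hence $\Phi_t$ preserves the mass. Joint continuity
and the first bound in \eqref{5.2} then follow from \eqref{2.9}.

Let $F=\cS_\e q$. From $q=VF$, \eqref{2.10}, and \eqref{2.8} we obtain
\begin{align*}
|q(x,y)-F(x,y)|&\leq e^{m/2}\|F(x)\|_{\cH}\int_{\bbR}dx'\,|q(x',y)|\,\|q(x')\|_{\cH} \\
&\leq m^{1/2}e^{m}\|F(x)\|_{\cH}\|F^\top(y)\|_{\cH} .
\end{align*}
The last step uses \eqref{2.8} for $q^\top$. Now let $F=e^{it\Delta}\cS_\e q_0$. By \eqref{A.1},
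$F$ lies in $L^4(\bbR\times\bbR^2)$, and the last two factors lie in $L^8_tL^4_x$ and
$L^8_tL^4_y$. All three norms are bounded by $C\|\cS_\e q_0\|_2$. H\"older's inequality in $t$
gives the second bound in \eqref{5.2}.

Let $\cM_t$ be the unitary operator in \eqref{A.2}. It preserves the singular values, and by
Lemma \ref{l2.4} it commutes with $\cS_\e$. By \eqref{A.2} and \eqref{2.9}, as $t\to\pm\infty$,
\begin{equation*}
\Phi_tq_0=\cS_\e^{-1}\cM_t\cF_\pm\cS_\e q_0+o(1)=\cM_t\cF_\pm q_\pm+o(1)=e^{it\Delta}q_\pm+o(1)
\end{equation*}
in $L^2(\bbR^2)$. The last assertion follows from the formula for $q_\pm$ and
Lemma \ref{l2.3}.
\end{proof}

For data that are merely square integrable, the word ``solution'' refers to the extension in
part $(ii)$. Formula \eqref{5.1} is the classical inverse scattering solution \cite{NP82},
\cite{Ni88}, \cite{FS92}. What Theorem \ref{t5.1} adds are the uniform bounds \eqref{5.2} and
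asymptotic completeness in $L^2$. For the defocusing Davey--Stewartson II equation the
corresponding results are due to Nachman, Regev, and Tataru \cite{NRT20}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Basic Facts on Linear Schr\"odinger Equations} \label{sA}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This appendix records the standard material used in Sections \ref{s4} and \ref{s5}. For
\eqref{A.1}--\eqref{A.4} we refer to \cite[Chs.~2, 7]{Ca03}. The Strichartz estimates state that
\begin{equation} \label{A.1}
\begin{gathered}
\|e^{it\partial_x^2}f\|_{L^4_tL^\infty_x}+\|e^{it\partial_x^2}f\|_{L^8_tL^4_x}\leq C\|f\|_2,
\quad f\in L^2(\bbR), \\
\|e^{it\Delta}F\|_{L^4(\bbR\times\bbR^2)}\leq C\|F\|_2, \quad F\in L^2(\bbR^2).
\end{gathered}
\end{equation}
By Minkowski's inequality, the first line also holds for $\cH$-valued $f$. Since
$e^{it\partial_y^2}$ is unitary in $\cH$, it then holds for $e^{it\Delta}F$ as well, with either
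variable as the outer one.

\begin{lemma} \label{lA.1}
Let $v_1,v_2\in C(J;L^2(\bbR))$ be real-valued. There are strongly continuous families $U_j(t)$ of
unitary operators in $L^2(\bbR)$ with the following properties. \\
$(i)$ For $f\in L^2(\bbR;\cH)$, the function $(U_j(t)\otimes I)f$ is the only solution of
$iw_t+w''+v_jw=0$, $w(0)=f$, in $C(J;L^2)\cap L^4_{\rm loc}(J;L^\infty)$. In operator norm, $U_j(t)$
depends continuously on $v_j$, locally uniformly in $t$. \\
$(ii)$ The function $(U_1(t)\otimes U_2(t))F_0$ solves $iF_t+\Delta F+(v_1(x)+v_2(y))F=0$, and every
solution in $C(J;H^1(\bbR^2))$ has this form.
\end{lemma}

\begin{proof}
On a time interval of length $\tau$,
\begin{equation*}
\|v_jw\|_{L^1_tL^2_x}\leq\tau^{3/4}\|v_j\|_{L^\infty_tL^2_x}\|w\|_{L^4_tL^\infty_x}.
\end{equation*}
By \eqref{A.1}, Duhamel's formula is therefore a contraction for small $\tau$, for scalar as well
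as for $\cH$-valued $w$. The $L^2$ norm is conserved because $v_j$ is real, and the equation can
be solved in both time directions. This gives $(i)$.

The same argument solves the equation in $(ii)$ uniquely in the space of $F\in C(J;L^2)$ for which
$F$ and $F^\top$ belong to $L^4_{\rm loc}(J;L^\infty(\bbR;\cH))$. This space contains
$C(J;H^1(\bbR^2))$. The solution equals $(U_1\otimes U_2)F_0$ when $F_0$ is a product, and hence
for all $F_0$ by linearity and density.
\end{proof}

The long-time behavior of the free group is described by
\begin{equation} \label{A.2}
\begin{gathered}
\lim_{t\to\pm\infty}\|e^{it\Delta}F-\cM_t\cF_\pm F\|_2=0, \quad F\in L^2(\bbR^2), \\
(\cM_tf)(X)=(2it)^{-1}e^{i|X|^2/(4t)}f\big(X/(2|t|)\big).
\end{gathered}
\end{equation}
Finally, the pseudoconformal transform of $f\in C([0,\infty);\Sigma)$ is
\begin{equation} \label{A.3}
\widetilde f(\tau,X)=\frac1{1-\tau}\exp\Big(-\frac{i|X|^2}{4(1-\tau)}\Big)
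f\Big(t,\frac X{1-\tau}\Big), \quad t=\frac\tau{1-\tau}, \; 0\leq\tau<1 .
\end{equation}
It belongs to $C([0,1);\Sigma)$. With $g=(i\partial_t+\Delta)f$, it satisfies
\begin{equation} \label{A.4}
(i\partial_\tau+\Delta)\widetilde f=(1-\tau)^{-2}\,\widetilde g, \qquad
e^{-it\Delta}f(t)=e^{i|X|^2/4}e^{-i\tau\Delta}\widetilde f(\tau).
\end{equation}

\end{document}
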